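\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{Minimax rates of convergence and optimal stability exponents
for the Calder\'on problem in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the recovery of a conductivity on a domain of $\R^d$, $d\geq2$, from a noisy
observation of its Dirichlet-to-Neumann map. The best possible error is known to lie between
two negative powers of $\log(1/\varepsilon)$, where $\varepsilon$ is the noise level. We find
the exact power for conductivities equal to one near the boundary. On a Sobolev ball $H^\alpha$
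with $\alpha>2+d/2$, it is $\alpha$ for the $L^2$ loss and $\alpha-d/2$ for the uniform loss.
On a H\"older ball $C^\alpha$ with $\alpha>2+d$, it is $\alpha$ for the uniform loss. The same
powers are optimal in the deterministic stability estimate. The lower bounds are obtained in
every dimension from a moment problem in dimension one.
\end{abstract}

\section{Introduction}

Electrical measurements are made on the boundary of a bounded smooth domain $D\subset\R^d$,
$d\geq 2$, whose conductivity $\gamma$ is unknown. A voltage $g$ on $\partial D$ creates the
potential $u_g$ defined by
$$
\operatorname{div}(\gamma\nabla u_g)=0\ \text{ in }D,\qquad u_g=g\ \text{ on }\partial D,
$$
and the boundary current $\Lambda_\gamma g=\gamma\,\partial_\nu u_g$. Let $(\varphi_j)_{j\geq1}$
be a real orthonormal basis of $L^2(\partial D)$ made of Laplace--Beltrami eigenfunctions, with
eigenvalues $0\leq\mu_1\leq\mu_2\leq\cdots$. In the model of Abraham and Nickl \cite{AN19}, the
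data are
\begin{equation}\label{model}
Y_{jk}=(1+\mu_j)^{-b/2}\langle(\Lambda_\gamma-\Lambda_1)\varphi_j,\varphi_k\rangle
+\varepsilon Z_{jk},\qquad j,k\geq1,
\end{equation}
where $b\in\R$ is fixed and the $Z_{jk}$ are independent standard Gaussian variables.

Our aim is to find the minimax rate for estimating $\gamma$ as $\varepsilon\to0$. The
deterministic form of the question is older: how far apart can two conductivities be if
$\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_*\leq\delta$? Here $\|\cdot\|_*$ is the operator norm
from $H^{1/2}(\partial D)$ to $H^{-1/2}(\partial D)$.

This inverse problem was posed by Calder\'on \cite{Cal80}, and it is the mathematical model of
electrical impedance tomography. Uniqueness for smooth conductivities is due to \cite{SU87} when
$d\geq3$ and to \cite{Nac96} when $d=2$. Both proofs go through the Schr\"odinger equation with
potential $q=\Delta\sqrt\gamma/\sqrt\gamma$, which has $m=\alpha-2$ derivatives when $\gamma$ has
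$\alpha$. For $d\geq3$ and conductivities bounded in $H^\alpha$, $\alpha>2+d/2$, Alessandrini
\cite{Ale88} proved a stability estimate of order $(\log 1/\delta)^{-\kappa}$ for some
$\kappa\in(0,1)$. Mandache \cite{Man01} showed that the logarithm cannot be avoided. What remains
to be found is the exponent $\kappa$.

The best exponents known to us are the following. For potentials in $W^{m,1}$ and the uniform
loss, Novikov \cite{Nov11} obtained $m-3$ when $d=3$, and Santacesaria \cite{San13} obtained
$m-2$ when $d=2$ for potentials of conductivity type. For potentials in $H^m$, $d\geq 3$ and the
$L^2$ loss, Isaev and Novikov \cite{IN14} obtained $2m/d$. In the other direction, Mandache's
entropy argument excludes exponents larger than $m(2d-1)/d$ for real $C^m$ potentials; see
\cite{KRS21} for a general theory of such arguments. His explicit example excludes exponents
larger than $m$, but it is complex valued. In the model (\ref{model}), for $d\geq3$, $H^\alpha$
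balls and the uniform loss, \cite{AN19} gives an upper bound with an unspecified positive exponent
and excludes exponents larger than $\alpha(2d-1)/d$. The exact exponent is left open there.

Our approach has a parallel in deconvolution. Building on Fan \cite{Fan91}, Dedecker and Michel
\cite{DM13} found the exact logarithmic rate of Wasserstein deconvolution with supersmooth errors,
and showed that it does not depend on the dimension. Their lower bound needs only a perturbation
in one variable which has no low frequencies. Their upper bound cuts off the frequencies at a
logarithmic level, so that only the bias matters. Our proofs have a similar structure for the nonlinear map
$\gamma\mapsto\Lambda_\gamma$. The single variable is the radius, and the absence of low
frequencies corresponds to the vanishing of moments. The new work lies in the nonlinear terms, which must
be cancelled exactly in the lower bound and absorbed without any loss in the upper bound.

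Some notation is needed. We write $\|\cdot\|_p$ for the norm of $L^p(\R^d)$, $B_\rho$ for the
closed ball of radius $\rho$ centered at $0$, $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)dx$,
$\jp\xi=(1+|\xi|^2)^{1/2}$ and $\|f\|_{H^s}=\|\jp\xi^s\hat f\|_2$. Let $\mathcal B^\alpha_p$ be
any Banach space lying, with continuous embeddings, between the Besov spaces $B^\alpha_{p,1}(\R^d)$
and $B^\alpha_{p,\infty}(\R^d)$. Examples are $H^\alpha$ ($p=2$), $W^{\alpha,p}$, and $C^\alpha$
($p=\infty$). Fix a compact set $K\subset D$ with nonempty interior, $M>0$ and
$\gamma_{\min}\in(0,1)$, and let
$$
\Gamma=\big\{\gamma:\R^d\to[\gamma_{\min},\infty)\ :\ \gamma=1\text{ outside }K,\
\|\gamma-1\|_{\mathcal B^\alpha_p}\leq M\big\}.
$$
Finally, put $d_{p,r}=d\max(1/p-1/r,0)$. Positive constants $c,C$ depend only on the fixed
parameters and may change from line to line.

\begin{thm}\label{main}
Let $d\geq2$ and $1\leq r\leq\infty$. Assume either that $p=2$ and $\alpha>2+d/2$, or that
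$2<p\leq\infty$ and $\alpha>2+d$. Let $\kappa=\alpha-d_{p,r}$. For $\delta$ and $\varepsilon$
small enough:
\begin{enumerate}
\item The modulus of stability satisfies
$$
c\,(\log 1/\delta)^{-\kappa}\leq
\sup\big\{\|\gamma_1-\gamma_2\|_r:\gamma_1,\gamma_2\in\Gamma,\
\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_*\leq\delta\big\}
\leq C\,(\log 1/\delta)^{-\kappa}.
$$
\item In the model (\ref{model}), with the infimum taken over all estimators,
$$
c\,(\log 1/\varepsilon)^{-\kappa}\leq
\inf_{\tilde\gamma}\ \sup_{\gamma\in\Gamma}\ \E_\gamma\|\tilde\gamma-\gamma\|_r
\leq C\,(\log 1/\varepsilon)^{-\kappa}.
$$
\end{enumerate}
\end{thm}

For $r\leq p$ the exponent equals $\alpha$, whatever the dimension. In both lower bounds, one of
the two conductivities to be distinguished is the constant $1$.

Section \ref{sec:lower} contains the lower bounds and Section \ref{sec:upper} the upper bounds,
each with its counterpart for Schr\"odinger potentials. Section \ref{sec:disc} describes the cases
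that we do not settle. Standard facts and three auxiliary proofs are collected in the appendices.

\section{Lower bounds}\label{sec:lower}

\subsection{Main result}

The lower bounds hold under weaker assumptions than those of Theorem \ref{main}.

\begin{thm}\label{lower}
Let $d\geq2$, $1\leq p,r\leq\infty$, $m>d/p$, $\alpha=m+2$ and $M>0$. For every large integer $N$
there is a smooth conductivity $\gamma_N\geq\gamma_{\min}$, equal to $1$ outside $K$, with the
following properties. If $q_N=\Delta\sqrt{\gamma_N}/\sqrt{\gamma_N}$, then
\begin{align}
\|q_N\|_{B^m_{p,1}}&\leq M, & \|q_N\|_r&\geq cN^{-m+d_{p,r}},\label{lq}\\
\|\gamma_N-1\|_{B^\alpha_{p,1}}&\leq M, & \|\gamma_N-1\|_r&\geq cN^{-\alpha+d_{p,r}},\label{lg}
\end{align}
and for every $t\geq0$,
\begin{equation}\label{invisible}
\|\Lambda_{\gamma_N}-\Lambda_1\|_{H^{-t}(\partial D)\to H^t(\partial D)}\leq C_t2^{-N/2}.
\end{equation}
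\end{thm}

Both lower bounds of Theorem \ref{main} follow. Decreasing $M$ in Theorem \ref{lower}, we have
$\gamma_N\in\Gamma$. For the first bound, compare $\gamma_N$ with $1$ for
$N=\lceil4\log(1/\delta)\rceil$. For the second, take $N=\lceil4\log(1/\varepsilon)\rceil$. By
(\ref{invisible}) with $t$ large and Weyl's law $1+\mu_j\asymp j^{2/(d-1)}$, the Kullback
divergence between the laws of the data under $\gamma_N$ and under $1$ is at most
$C2^{-N}\varepsilon^{-2}\leq1/2$. Their total variation distance is then at most $1/2$. By Le Cam's
two-point argument (see \cite[Chapter 2]{Tsy09}), every estimator has risk at least
$\|\gamma_N-1\|_r/4$ at one of the two points.

\subsubsection{Radial potentials and moments in dimension one}

Let $q$ be a real radial function supported in $B_1$, with $\|q\|_\infty\leq1$. We identify radial
functions with functions of the radius. Let $P$ be a homogeneous harmonic polynomial of degree
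$\ell$, and $\nu=2\ell+d-2$. The function $u(x)=P(x)y(|x|)$ solves $\Delta u=qu$ when
$(\rho^{\nu+1}y')'=\rho^{\nu+1}qy$. The solution with $y(0)=1$ is
\begin{equation}\label{series}
y_\ell=\sum_{n\geq0}T^n1,\qquad
Ty(\rho)=\int_0^\rho t^{-\nu-1}\int_0^tq(s)y(s)s^{\nu+1}\,ds\,dt .
\end{equation}
The norm of $T$ on $L^\infty[0,1]$ is at most $\|q\|_\infty/4$. Hence
$|y_\ell-1|\leq\|q\|_\infty/3$ on $[0,1]$, and $y_\ell'(\rho)=O(\rho)$. If $y_\ell'(1)=0$, then
$y_\ell$ is constant on $[1,\infty)$, and
\begin{equation}\label{uP}
u_P(x)=P(x)\,y_\ell(|x|)/y_\ell(1)
\end{equation}
solves $\Delta u=qu$ on $\R^d$ and coincides with $P$ outside $B_1$.

The next lemma writes all the numbers $y_\ell'(1)$ as moments of one function $q+R(q)$. This
function is the radial Born approximation studied in \cite{BCMM22}; after a change of variable it
is Simon's $A$-amplitude \cite{Sim99}. We need estimates in the norm
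$$
\tn F=\max\big(\|F\|_\infty,\ \|F\|_1/V\big),
$$
where $V>0$ is a parameter. Observe that $\|F\|_r\leq V^{1/r}\tn F$ for every $r$.

\begin{lem}\label{born}
To each radial $q$ supported in $B_1$ with $\tn q\leq1/2$ one can associate a radial function
$R(q)$, with $R(0)=0$, so that:
\begin{enumerate}
\item if $q$ is supported in $B_\rho$, so is $R(q)$;
\item $\tn{R(q)-R(\tilde q)}\leq6\max(\tn q,\tn{\tilde q})\,\tn{q-\tilde q}$;
\item $|\mathbb S^{d-1}|\,y_\ell'(1)=\int(q+R(q))(x)\,|x|^{2\ell}dx$ for all $\ell\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\Sigma_n=\{1>s_1>t_1>s_2>\dots>t_{n-1}>s_n>0\}$ put
$\varrho=(s_1\cdots s_n)/(t_1\cdots t_{n-1})$, so that $s_n\leq\varrho\leq s_1$. By (\ref{series}),
\begin{equation}\label{expand}
y_\ell'(1)=\int_0^1q\,y_\ell\,s^{\nu+1}ds
=\sum_{n\geq1}\int_{\Sigma_n}\varrho^\nu\prod_{i=1}^nq(s_i)s_i\,ds_i\prod_{i=1}^{n-1}\frac{dt_i}{t_i}.
\end{equation}
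Let $n\geq2$ and let $\psi\geq0$ be a Borel function on $(0,1)$. In the integral below, replace
the variable $t_{n-1}$ by $\varrho$, and then integrate $s_n$ over $(0,\varrho)$. The remaining
variables range over $\Sigma_{n-1}$, where the remaining integrand is at most $1$. Thus
$$
\int_{\Sigma_n}\psi(\varrho)\prod s_i\,ds_i\prod\frac{dt_i}{t_i}
\leq\frac12\int_0^1\psi(\varrho)\varrho\,d\varrho .
$$
For bounded $q_1,\dots,q_n$, the image under $\varrho$ of the measure
$\prod q_i(s_i)s_ids_i\prod dt_i/t_i$ can therefore be written
$R_n(q_1,\dots,q_n)(\varrho)\,\varrho\,d\varrho$, with $\|R_n\|_\infty\leq\prod\|q_i\|_\infty$.
Since $\varrho\leq s_1$,
$$
\int_0^1|R_n|\varrho^{d-1}d\varrho
\leq\int_{\Sigma_n}\varrho^{d-1}\prod|q_i(s_i)|\,ds\,dt
\leq\int_0^1|q_1(s)|s^{d-1}ds\ \prod_{i\geq2}\|q_i\|_\infty .
$$
So $R_n$ is $n$-linear, of norm at most $1$ for $\tn\cdot$, and does not depend on $\ell$. Define
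$R(q)=\sum_{n\geq2}R_n(q,\dots,q)$. Item 1 follows from $\varrho\leq s_1$, item 2 from
$\sum_{n\geq2}nx^{n-1}\leq6x$ on $[0,1/2]$, and item 3 from (\ref{expand}).
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

The conductivity must be constant outside $K$, so band-limited kernels cannot be used. The
following substitute is constructed in Appendix \ref{app:aux}.

\begin{lem}\label{kernel}
There are real radial functions $h_N\in C^\infty$, supported in $B_N$, which converge in the
Schwartz space to some $h$ as $N\to\infty$, and satisfy $\hat h_N(\xi)=1+O(|\xi|^{N+1})$ as
$\xi\to0$.
\end{lem}

Put $k_\rho(x)=(N/\rho)^dh_N(Nx/\rho)$. This kernel is supported in $B_\rho$, and
\begin{equation}\label{kbound}
\|\partial^\beta k_\rho\|_1\leq C_\beta(N/\rho)^{|\beta|}
\end{equation}
for every multi-index $\beta$. Write $F\equiv G$ when $F$ and $G$ have the same moments up to order
$N$. Then $k_\rho\star F\equiv F$ for every compactly supported integrable $F$.

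\subsubsection{Construction in the unit ball}

\noindent{\bf A perturbation with vanishing moments.}
Take $V=1$ if $r\leq p$, and $V=N^{-d}$ if $r>p$. For large $N$ we choose a real radial function
$H$, supported in $B_{1/2}$, such that
\begin{equation}\label{H}
H\equiv0,\qquad \tn{\partial^\beta H}\leq C_\beta N^{|\beta|},\qquad \|H\|_r\geq cV^{1/r}.
\end{equation}

If $r>p$, let $H=N^{-d}(k_{1/4}-k_{1/2})$. The first two properties are clear. Moreover $H(x/N)$
converges in $L^r$ to $4^dh(4x)-2^dh(2x)$. This limit is not zero, since $\hat h(0)=1$ and
$\hat h$ vanishes at infinity. The third property follows.

If $r\leq p$, let $H=H_0-k_{1/4}\star H_0$, where $H_0(x)=\chi_0(|x|)\cos(LN|x|)$ and $\chi_0$ is
a nonzero smooth function supported in $(1/8,1/4)$. With $X(x)=\chi_0(|x|)x/|x|$,
$$
LN\,H_0=\operatorname{div}\big(X\sin(LN|x|)\big)-\sin(LN|x|)\operatorname{div}X .
$$
Hence $\|k_{1/4}\star H_0\|_1\leq C/L$ by (\ref{kbound}). On the other hand, $\|H_0\|_1$ has a
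positive limit independent of $L$. Fixing $L$ large gives $\|H\|_1\geq c$, and (\ref{H}) follows.

\medskip
\noindent{\bf Cancellation of the nonlinear term.}
Let $\eta>0$ be small, and $\rho_j=1/(2j(j+1))$, so that $\sum_{j\geq1}\rho_j=1/2$. Starting from
$q^{(-1)}=0$ and $q^{(0)}=w_0=\eta H$, define for $j\geq1$
$$
w_j=-k_{\rho_j}\star\big(R(q^{(j-1)})-R(q^{(j-2)})\big),\qquad q^{(j)}=q^{(j-1)}+w_j .
$$
By item 1 of Lemma \ref{born}, $q^{(j)}$ is radial and supported in the ball of radius
$1/2+\rho_1+\dots+\rho_j<1$. Let $C_0\geq\tn H$. As long as the iterates have norm at most
$2C_0\eta\leq1/2$, item 2 and (\ref{kbound}) give $\tn{w_j}\leq C_1\eta\tn{w_{j-1}}$, with $C_0,C_1$
independent of $N$ and $j$. If $C_1\eta\leq1/2$, this bound on the iterates holds for all $j$ by
induction. Putting the derivatives on the kernel, we also get
$$
\tn{\partial^\beta w_j}\leq C_\beta(j^2N)^{|\beta|}\,\eta\,(C_1\eta)^j,\qquad j\geq1 .
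$$
Consequently $q=\sum_{j\geq0}w_j$ is smooth, radial, supported in $B_1$, and
$\tn{\partial^\beta(q-\eta H)}\leq C_\beta\eta^2N^{|\beta|}$. For $\eta$ below a constant,
(\ref{H}) then gives
\begin{equation}\label{qsize}
\tn{\partial^\beta q}\leq C_\beta\eta N^{|\beta|},\qquad\|q\|_r\geq c\eta V^{1/r}.
\end{equation}
Summing the definitions of $w_0,\dots,w_j$ gives $q^{(j)}\equiv-R(q^{(j-1)})$. In the limit,
$q+R(q)\equiv0$. By item 3 of Lemma \ref{born},
\begin{equation}\label{vanish}
y_\ell'(1)=0\qquad\text{for }0\leq\ell\leq N/2 .
\end{equation}

\medskip
\noindent{\bf The conductivity.}
Let $a$ be the function (\ref{uP}) for $P=1$, and $\gamma=a^2$. Then $\Delta a=qa$, so $a$ is
smooth. Also $a=1$ outside $B_1$, and $\|a-1\|_\infty\leq C\eta$. The function $a-1$ is the
convolution of $qa$ with the fundamental solution of $\Delta$, which is locally integrable together
with its gradient. Hence $\|a-1\|_p\leq C\|qa\|_p$ and
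$\|\nabla\partial^\beta a\|_\infty\leq C\|\partial^\beta(qa)\|_\infty$. By induction,
$\|\partial^\beta a\|_\infty\leq C_\beta N^{|\beta|}$. It follows that $qa$ also satisfies
(\ref{qsize}).

Now choose $\eta=c_0N^{-m}V^{-1/p}$, which tends to $0$ since $m>d/p$. For an integer $n>m$ one
has $\|F\|_{B^m_{p,1}}\leq C\|F\|_p^{1-m/n}\|F\|_{W^{n,p}}^{m/n}$. So $q$ and $qa$ have norm at
most $Cc_0$ in $B^m_{p,1}$, and
$$
\|a-1\|_{B^{m+2}_{p,1}}\leq C\big(\|a-1\|_p+\|\Delta a\|_{B^m_{p,1}}\big)\leq Cc_0 .
$$
Since $B^\alpha_{p,1}$ is an algebra, the upper bounds in (\ref{lq}) and (\ref{lg}) hold for $c_0$
small. The lower bound in (\ref{lq}) is (\ref{qsize}). For the one in (\ref{lg}), Taylor's formula
for the heat semigroup gives $\|\Delta F\|_r\leq2\|F\|_r/t+t\|\Delta^2F\|_r/2$ for all $t>0$, that
is, $\|\Delta F\|_r^2\leq4\|F\|_r\|\Delta^2F\|_r$. Taking $F=a-1$,
$$
\|\gamma-1\|_r\geq\|a-1\|_r\geq\frac{\|qa\|_r^2}{4\|\Delta(qa)\|_r}
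\geq c\,\eta V^{1/r}N^{-2}=c'N^{-\alpha+d_{p,r}} .
$$

\subsubsection{The general domain}

After a translation and a dilation, which only affect the constants, we may assume that
$B_1\subset K$ and $B_2\subset D$. Let $\gamma_N=\gamma$ be as above. It remains to prove
(\ref{invisible}).

Let $g_1,g_2$ be smooth functions on $\partial D$. Let $v$ be the harmonic extension of $g_1$, and
$P$ its Taylor polynomial of degree $\lfloor N/2\rfloor$ at $0$. By (\ref{vanish}), we can apply
(\ref{uP}) to each homogeneous part of $P$. Summing and dividing by $a$ gives a solution $U$ of
$\operatorname{div}(\gamma\nabla U)=0$ with $U=P$ outside $B_1$. Both $U-P$ and the divergence-free
field $\gamma\nabla U-\nabla P$ have compact support in $D$. Hence
$$
\int\gamma\nabla(U-P)\cdot\nabla u_{g_2}=0,\qquad
\int(\gamma\nabla U-\nabla P)\cdot\nabla u_{g_2}=0 .
$$
Subtracting, $\int(\gamma-1)\nabla P\cdot\nabla u_{g_2}=0$. By Lemma \ref{DN} of Appendix
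\ref{app:known},
$$
|\langle(\Lambda_\gamma-\Lambda_1)g_1,g_2\rangle|
=\Big|\int(\gamma-1)\nabla(v-P)\cdot\nabla u_{g_2}\Big|
\leq C_t\|\nabla(v-P)\|_{L^2(B_1)}\|g_2\|_{H^{-t}} .
$$
The gradients of the homogeneous parts of $v$ are orthogonal on every ball centered at $0$.
Therefore
$\|\nabla(v-P)\|_{L^2(B_1)}\leq2^{-N/2}\|\nabla v\|_{L^2(B_2)}\leq C_t2^{-N/2}\|g_1\|_{H^{-t}}$,
and (\ref{invisible}) is proved. \qed

\section{Upper bounds}\label{sec:upper}

We first treat the Schr\"odinger equation, and then return to conductivities and to the model
(\ref{model}). After a translation and a dilation we assume that $D\subset B_{1/2}$.

\subsection{Schr\"odinger potentials}

Let $q_1,q_2\in H^s$, $s>d/2$, be supported in $K$. By elliptic regularity, the $H^1(D)$ solutions
of $\Delta u=q_ju$ belong to $H^{s+2}_{\rm loc}(D)$. For $f\in H^{-s-2}$ supported in $K$ we may
thus define
$$
\cN(f)=\sup\big\{|\langle f,u_1u_2\rangle|\ :\ \Delta u_j=q_ju_j\text{ in }D,\
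\|u_j\|_{H^1(D)}\leq1\big\},
$$
where the $u_j$ are complex valued. Let $J=(1-\Delta)^{-1}$.

\begin{thm}\label{upper}
Assume either that $p=2$ and $m>d/2$, or that $2<p\leq\infty$ and $m>d$. Let $q_1,q_2$ be
supported in $K$, with $\|q_j\|_{B^m_{p,\infty}}\leq M$, and let $f=q_1-q_2$. If
$\cN(f)\leq\delta$ and $\delta$ is small enough, then
$$
\|f\|_p\leq C(\log1/\delta)^{-m},\qquad\|Jf\|_p\leq C(\log1/\delta)^{-m-2}.
$$
\end{thm}

As in \cite{SU87,Ale88}, we test $f$ against products of exponential solutions. As in
\cite{Nov11,IN14,AS19}, the remainder is bounded in terms of $f$ itself and then absorbed. To
reach the exact exponent, each frequency $\xi$ must be recovered from solutions of size
$e^{C|\xi|}$, and the remainder must be small as an operator on the space in which the loss is
measured.

\subsubsection{Proof of Theorem \ref{upper}}

Fix $s<m$, with $s>d/2$ if $p=2$ and $s>d$ if $p>2$. Having compact support, the $q_j$ are bounded
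in $B^m_{2,\infty}$, hence in $H^s$. Let $f=\sum_\lambda P_\lambda f$, $\lambda=1,2,4,\dots$, be a
Littlewood--Paley decomposition. For $\lambda\geq2$, $P_\lambda$ has multiplier $\psi(\xi/\lambda)$,
with $\psi$ smooth and supported in $\{1/2\leq|\omega|\leq2\}$.

\begin{prop}\label{linear}
Let $s>d/2$, and let $q_1,q_2$ be supported in $K$ with $\|q_j\|_{H^s}\leq M'$. There are
$\lambda_0$ and $C$, independent of $q_1,q_2$, such that the following holds for every
$\tau\geq\lambda_0$ and every $f$ supported in $K$.
\begin{enumerate}
\item If $0\leq\theta<1$, $0\leq t\leq s+\theta$ and $f\in H^{-t}$, then
\begin{equation}\label{mid}
\|\jp\xi^{1-\theta-t}\hat f\|_{L^2(\lambda_0\leq|\xi|\leq\tau)}
\leq Ce^{C\tau}\cN(f)+C\|f\|_{H^{-t}} .
\end{equation}
\item If $0\leq t<s+1$ and $f\in H^{-t}$, then
\begin{equation}\label{full}
\|f\|_{H^{-t}}\leq Ce^{C\tau}\cN(f)+C\|\jp\xi^{-t}\hat f\|_{L^2(|\xi|>\tau)} .
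\end{equation}
\item If $s>d$, $2\leq p\leq\infty$, $f\in L^p$ and $\lambda\geq\lambda_0$, then
\begin{equation}\label{block}
\|P_\lambda f\|_p\leq Ce^{C\lambda}\cN(f)+C\lambda^{-1}\|f\|_p .
\end{equation}
\end{enumerate}
\end{prop}

We first deduce Theorem \ref{upper}. Take $\tau=c\log(1/\delta)$, with $c$ so small that every
term $e^{C\tau}\delta$ met below is at most $\delta^{1/2}$. Such terms are negligible with respect
to any power of $\tau$. Since $f$ is bounded in $B^m_{2,\infty}$, (\ref{full}) gives
\begin{equation}\label{neg}
\|f\|_{H^{-t}}\leq C\tau^{-m-t}\qquad(0\leq t<s+1).
\end{equation}
The values $t=0$ and $t=2$ are allowed because $s>1$. This settles the case $p=2$.

For $p>2$ we use three bounds:
$$
\|P_\lambda f\|_p\leq C
\begin{cases}
\lambda^{d/2+s-1}\,\tau^{-m-s}&\text{if }\lambda\leq\tau^{2/3},\\
\delta^{1/2}+\lambda^{-1}\|f\|_p&\text{if }\tau^{2/3}<\lambda\leq\tau,\\
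\lambda^{-m}&\text{if }\lambda>\tau .
\end{cases}
$$
The first follows from Bernstein's inequality, from (\ref{neg}) with $t=s$ and, when
$\lambda\geq2\lambda_0$, from (\ref{mid}) with $\theta=0$ and $t=s$. The second is (\ref{block}),
and the third is the smoothness assumption. Summing over $\lambda$,
$$
\|f\|_p\leq C\big(\tau^{-m-(s-d+2)/3}+\tau^{-2/3}\|f\|_p+\tau^{-m}\big),
$$
whence $\|f\|_p\leq C\tau^{-m}$. Next, $\|JP_\lambda f\|_p\leq C\lambda^{-2}\|P_\lambda f\|_p$ and
$d/2+s-3>0$. The same three bounds therefore give
$$
\|Jf\|_p\leq C\big(\tau^{-m-2-(s-d)/3}+\tau^{-2}\|f\|_p+\tau^{-m-2}\big)\leq C\tau^{-m-2}.
$$
This proves Theorem \ref{upper}. \qed

\medskip
The proof of Proposition \ref{linear} uses the following version of the solutions of \cite{SU87},
built with H\"ahner's periodic operator \cite{Hah96}. Let $\mathcal S$ be the set of matrices
$S=\sigma U$ with $U$ orthogonal and $1/8\leq\sigma\leq2$, and let $e_1,e_2$ be the first two
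coordinate vectors.

\begin{lem}\label{cgo}
Let $s>d/2$, and let $q$ be supported in $K$ with $\|q\|_{H^s}\leq M'$. There are $\tau_0\geq1$
and $C$, independent of $q$, with the following properties.
\begin{enumerate}
\item For $\tau\geq\tau_0$, $S\in\mathcal S$ and $\zeta=\tau S(e_1+ie_2)$, the equation
$\Delta u=qu$ has a solution $u=e^{\zeta\cdot x}(1+v)$ in $D$, with
$\|v\|_{H^{s+\theta}(\R^d)}\leq C\tau^{\theta-1}$ for $0\leq\theta\leq1$.
\item Let $\omega\mapsto S(\omega)\in\mathcal S$ be a fixed smooth map on the closure of a ball
$\Omega\subset\R^d$. After increasing $\tau_0$ and $C$, the function $v(\omega,x)$ satisfies
$\|v\|_{H^s(\Omega\times\R^d)}\leq C/\tau$.
\item For $F\in H^s$ supported in $K$, there is $z$ with $\Delta z-qz=F$ in $D$ and
$\|z\|_{H^{s+1}(\R^d)}\leq C\|F\|_{H^s}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi$ be smooth, supported in $B_2$ and equal to $1$ on $B_1$. Put $\zeta_0=\tau(e_1+ie_2)$.
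For $F$ supported in $B_1$, define
$$
G_\tau F(y)=\frac{\chi(y)}{(2\pi)^d}\sum_{k\in\mathbb Z^d+e_1/2}
\frac{\hat F(k)e^{ik\cdot y}}{-|k|^2-2\tau k_2+2i\tau k_1}.
$$
Then $(\Delta+2\zeta_0\cdot\nabla)G_\tau F=F$ inside $B_1$. The modulus of the denominator is at
least $\tau$, and at least $|k|^2/2$ when $|k|\geq4\tau$. It is thus at least
$c\tau^{1-\theta}\jp k^\theta$, and
\begin{equation}\label{G}
\|G_\tau F\|_{H^{t+\theta}}\leq C\tau^{\theta-1}\|F\|_{H^t}\qquad(t\geq0,\ 0\leq\theta\leq1).
\end{equation}
Put $y=S^Tx$ and $q_S(y)=\sigma^{-2}q(x)$. The image of $D$ lies in $B_1$. As $H^s$ is an algebra,
the equation $w=G_\tau(q_S(1+w))$ is solved by a Neumann series for large $\tau$. Item 1 holds with
$v(x)=w(S^Tx)$.

For item 2, we sum the same series in the norm
$$
\|w\|_{H^s(\Omega\times\R^d)}+\sup_\omega\|w(\omega,\cdot)\|_{H^s(\R^d)} .
$$
It dominates the uniform norm, so it is an algebra norm by Lemma \ref{besov}. The operator $G_\tau$
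acts on $y$ only, and $H^s(\Omega\times\R^d)=H^s(\Omega;L^2)\cap L^2(\Omega;H^s)$. By (\ref{G}),
its norm is again at most $C/\tau$. Finally, the diffeomorphism
$(\omega,x)\mapsto(\omega,S(\omega)^Tx)$ and its inverse act boundedly on functions whose support
lies in a fixed bounded set. This bounds the norm of $q_S$, and transfers the estimate from $w$ to
$v$.

For item 3, take $\tau=\tau_0$ and
$z=e^{\zeta_0\cdot x}G_\tau(I-qG_\tau)^{-1}(e^{-\zeta_0\cdot x}F)$.
\end{proof}

We also need the completeness of the products $u_1u_2$. The next lemma is proved in Appendix
\ref{app:aux}, by the arguments of \cite{SU87} for $d\geq3$ and of Bukhgeim \cite{Buk08} for $d=2$.
The only part of Proposition \ref{linear} used there is (\ref{mid}).

\begin{lem}\label{complete}
Let $q_1,q_2\in H^s$ and $f\in H^{-t}$ be supported in $K$, with $s>d/2$ and $0\leq t<s+1$. If
$\cN(f)=0$, then $f=0$.
\end{lem}

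\noindent{\bf Proof of (\ref{mid}).}
Let $|\xi|\geq\lambda_0=2\tau_0$. Choose orthogonal matrices with $S_1e_1=-S_2e_1$ and
$S_1e_2=S_2e_2=-\xi/|\xi|$. Apply Lemma \ref{cgo} to $(q_j,S_j)$ with the parameter $|\xi|/2$.
Then $\zeta_1+\zeta_2=-i\xi$, so that
\begin{equation}\label{identity}
\hat f(\xi)=\langle f,u_1u_2\rangle-\langle f,e^{-i\xi\cdot x}A\rangle,\qquad A=v_1+v_2+v_1v_2 .
\end{equation}
We have $\|u_j\|_{H^1(D)}\leq Ce^{C|\xi|}$ and $\|A\|_{H^{s+\theta}}\leq C|\xi|^{\theta-1}$. By
duality,
$$
\jp\xi^{2-2\theta}|\hat f(\xi)|^2\leq Ce^{C|\xi|}\cN(f)^2
+C\int\jp{\xi-\xi'}^{-2(s+\theta)}|\hat f(\xi')|^2d\xi' .
$$
Multiply by $\jp\xi^{-2t}$, integrate over $\lambda_0\leq|\xi|\leq\tau$, and use Lemma \ref{conv}.

\medskip
\noindent{\bf Proof of (\ref{full}).}
Choose $\theta<1$ with $t\leq s+\theta$. By (\ref{mid}), there is a constant
$\lambda_1\geq\lambda_0$ such that
$$
\|\jp\xi^{-t}\hat f\|_{L^2(\lambda_1\leq|\xi|\leq\tau)}\leq Ce^{C\tau}\cN(f)+\tfrac12\|f\|_{H^{-t}} .
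$$
It is then enough to prove that
\begin{equation}\label{low}
\|\hat f\|_{L^2(|\xi|\leq\lambda_1)}\leq C\cN(f)+\tfrac14\|f\|_{H^{-t}} .
\end{equation}
Suppose that no constant works. There are then admissible potentials $q_{1,n},q_{2,n}$, with
associated seminorms $\cN_n$, and distributions $f_n$ supported in $K$, such that
$$
\|\hat f_n\|_{L^2(|\xi|\leq\lambda_1)}=1,\qquad\|f_n\|_{H^{-t}}\leq4,\qquad\cN_n(f_n)\to0 .
$$
Pick $s'\in(d/2,s)$ with $t<s'+1$. Along a subsequence, $q_{j,n}\to q_j\in H^s$ strongly in
$H^{s'}$, and $f_n\to f$ weakly in $H^{-t}$. The supports lie in $K$, so $\hat f_n\to\hat f$ locally
uniformly, and $f\neq0$.

Let $u_j\in H^1(D)$ solve $\Delta u_j=q_ju_j$. Item 3 of Lemma \ref{cgo}, used with $s'$, gives
functions $z_{j,n}\to0$ in $H^{s'+1}$ with $(\Delta-q_{j,n})z_{j,n}=(q_{j,n}-q_j)u_j$ in $D$. Then
$u_{j,n}=u_j+z_{j,n}$ solves the equation with potential $q_{j,n}$. These solutions are bounded in
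$H^1(D)$, and $u_{1,n}u_{2,n}\to u_1u_2$ in $H^{s'+1}_{\rm loc}(D)$. Hence
$\langle f,u_1u_2\rangle=\lim\langle f_n,u_{1,n}u_{2,n}\rangle=0$. This contradicts Lemma
\ref{complete}, and (\ref{low}) is proved.

\medskip
\noindent{\bf Proof of (\ref{block}).}
By a finite partition of unity, we may replace $\psi$ by a smooth function supported in a small
open ball $\Omega$ centered at a point of $\{1/2\leq|\omega|\leq2\}$. On $\overline\Omega$ there
are smooth orthogonal matrices $U_j(\omega)$ with $U_1e_1=-U_2e_1$ and
$U_1e_2=U_2e_2=-\omega/|\omega|$. Apply Lemma \ref{cgo} with $S_j=|\omega|U_j/2$ and the parameter
$\lambda$. Then (\ref{identity}) holds for $\xi=\lambda\omega$. By items 1 and 2 of that lemma and
by Lemma \ref{besov}, the function $\psi(\omega)A(\omega,x)$ has norm at most $C/\lambda$ in
$H^s(\R^{2d})$. Since $s>d$, its Fourier transform is integrable:
$$
\psi(\omega)A(\omega,x)=\iint W(z,k)e^{iz\cdot\omega+ik\cdot x}\,dz\,dk,\qquad
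\iint|W|\leq C/\lambda .
$$
Let $\tilde\psi\in C_c^\infty(\Omega)$ be equal to $1$ on the support of $\psi$. From
(\ref{identity}),
$$
\psi(\xi/\lambda)\hat f(\xi)=\psi(\xi/\lambda)\langle f,u_1u_2\rangle
-\iint W(z,k)\,\Big[e^{iz\cdot\xi/\lambda}\,\tilde\psi(\xi/\lambda)\,\hat f(\xi-k)\Big]dz\,dk .
$$
By the Hausdorff--Young inequality, the first term is the Fourier transform of a function of $L^p$
norm at most $Ce^{C\lambda}\cN(f)$. The bracket is the Fourier transform of a function obtained
from $f$ by a modulation, a convolution with a kernel of bounded $L^1$ norm, and a translation.
That function has $L^p$ norm at most $C\|f\|_p$, uniformly in $z$ and $k$. This gives
(\ref{block}), and completes the proof of Proposition \ref{linear}. \qed

\subsection{Conductivities}

We now prove the two upper bounds of Theorem \ref{main}.

\medskip
\noindent{\bf Stability.}
Let $\gamma_1,\gamma_2\in\Gamma$ satisfy $\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_*\leq\delta$.
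Put $a_j=\sqrt{\gamma_j}$, $q_j=\Delta a_j/a_j$, $f=q_1-q_2$ and $L=\log(1/\delta)$. By Lemma
\ref{besov}, the $q_j$ are bounded in $B^{\alpha-2}_{p,\infty}$. By Lemma \ref{DN},
$\cN(f)\leq C\delta$. Theorem \ref{upper} gives $\|Jf\|_p\leq CL^{-\alpha}$.

Let $a=a_1a_2$. This function is bounded below, and it is bounded in $C^2$ since $\alpha-d/p>2$.
The function $w=\log(a_1/a_2)$ is supported in $K$ and, as noted in \cite{Ale88}, it satisfies
$\operatorname{div}(a\nabla w)=af$. Given $F\in C_c^\infty(D)$, let $z\in H^1_0(D)$ solve
$\operatorname{div}(a\nabla z)=F$. Let $\chi\in C_c^\infty(D)$ be equal to $1$ near $K$. Then
$$
\int wF=\int afz=\int Jf\cdot(1-\Delta)(\chi az).
$$
Since $a\Delta z=F-\nabla a\cdot\nabla z$, we have $|(1-\Delta)(\chi az)|\leq C(|F|+|z|+|\nabla z|)$.
By Lemma \ref{elliptic}, the right side has $L^{p'}(D)$ norm at most $C\|F\|_{p'}$, where
$p'\in[1,2]$ is the conjugate exponent. Hence
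$$
\|\gamma_1-\gamma_2\|_p\leq C\|w\|_p\leq C\|Jf\|_p\leq CL^{-\alpha}.
$$
For $r\leq p$ we conclude by H\"older's inequality. For $r>p$, Bernstein's inequality gives
$$
\|\gamma_1-\gamma_2\|_r\leq C\sum_\lambda\lambda^{d_{p,r}}\min(L^{-\alpha},\lambda^{-\alpha})
\leq CL^{-\kappa}.
$$

\medskip
\noindent{\bf Estimation.}
As in \cite{AN19}, we first estimate $\Lambda_\gamma$ at a polynomial rate. Let
$n=\lceil\varepsilon^{-\eta}\rceil$ with $\eta>0$ small. Consider the contrast
$\max_{j,k\leq n}|Y_{jk}-\E_{\gamma'}Y_{jk}|$, for $\gamma'\in\Gamma$. Fix a sequence in $\Gamma$
whose $n\times n$ mean matrices are dense among those of $\Gamma$. Let $\hat\gamma$ be the first
term whose contrast is within $\varepsilon$ of the infimum. The mean matrices of $\hat\gamma$ and of
the true $\gamma$ then differ entrywise by at most $\varepsilon(1+2\max_{j,k\leq n}|Z_{jk}|)$.

By Lemma \ref{DN} and Weyl's law,
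$|\langle(\Lambda_{\gamma'}-\Lambda_1)\varphi_j,\varphi_k\rangle|\leq C(jk)^{-2}$ uniformly on
$\Gamma$. Bounding the operator norm by the sum of the moduli of the entries, we get
$$
\E_\gamma\|\Lambda_{\hat\gamma}-\Lambda_\gamma\|_*\leq Cn^{C'}\varepsilon+C/n,
$$
with $C'$ depending only on $b$ and $d$. For small $\eta$ this is at most $C\varepsilon^\eta$. So
$\|\Lambda_{\hat\gamma}-\Lambda_\gamma\|_*\leq\varepsilon^{\eta/2}$ outside an event of probability
at most $C\varepsilon^{\eta/2}$. As $\Gamma-1$ is bounded in $L^r$, the stability estimate gives
$\E_\gamma\|\hat\gamma-\gamma\|_r\leq C(\log1/\varepsilon)^{-\kappa}$. The same estimator works for
all $r$. Theorem \ref{main} is proved. \qed

\subsection{Examples of exponents}

\paragraph{Sobolev conductivities.}
On a ball of $H^\alpha$ with $\alpha>2+d/2$, the minimax rate is $(\log1/\varepsilon)^{-\alpha}$ in
$L^2$ and $(\log1/\varepsilon)^{-(\alpha-d/2)}$ in $L^\infty$. The second rate determines the
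exponent left open in \cite{AN19}.

\paragraph{H\"older conductivities.}
On a ball of $C^\alpha$ with $\alpha>2+d$, the minimax rate is $(\log1/\varepsilon)^{-\alpha}$ in
every $L^r$, $1\leq r\leq\infty$.

\paragraph{Real Schr\"odinger potentials.}
Suppose that $0$ is not a Dirichlet eigenvalue of $-\Delta+q_j$, and let $\Lambda^{q_j}$ be the
corresponding Dirichlet-to-Neumann map. By Green's formula,
$\cN(q_1-q_2)\leq C\|\Lambda^{q_1}-\Lambda^{q_2}\|_*$. For potentials supported in $K$ and bounded
in $C^m$, $m>d$, Theorem \ref{upper} shows that
$$
\|\Lambda^{q_1}-\Lambda^{q_2}\|_*\leq\delta\quad\Longrightarrow\quad
\|q_1-q_2\|_\infty\leq C(\log1/\delta)^{-m}.
$$
The real potentials of Theorem \ref{lower} satisfy $\Lambda^{q_N}=\Lambda_{\gamma_N}$, so this order
is attained by the pair $(q_N,0)$. The optimal exponent in the setting of \cite{Man01} is therefore
$m$ when $m>d$, and it is at most $m$ for every $m>0$. Likewise, the optimal $L^2$ exponent on a
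ball of $H^m$, $m>d/2$, is $m$. Finally, Theorem \ref{lower} with $p=1$ and $r=\infty$ shows that
the exponents $m-3$ of \cite{Nov11} and $m-2$ of \cite{San13} cannot be improved on balls of
$W^{m,1}$.

\section{Discussion}\label{sec:disc}

The exponent $\kappa$ is the order of the bias made by keeping only the frequencies below
$\log(1/\varepsilon)$. In this sense the Calder\'on problem behaves like a supersmooth
deconvolution problem, and its nonlinearity has no effect on the rate.

Our upper bounds do not cover the whole range of Theorem \ref{lower}. They leave out $p<2$, and
$2+d/p<\alpha\leq2+d$ when $p>2$. The condition $\alpha>2+d$ comes mainly from the proof of
(\ref{block}), where the amplitude must have an integrable Fourier transform in $2d$ variables. We
do not know whether it is necessary. We have also not treated conductivities that vary up to the
boundary. Lastly, the constant in (\ref{low}) is obtained by compactness and is not explicit, and
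our estimator is not meant for computation. Whether the posterior mean studied in \cite{AN19}
attains the exponent $\kappa$ is a separate question.

\appendix

\section{Known lemmas}\label{app:known}

The first lemma gathers classical identities; see \cite{Ale88,SU87}.

\begin{lem}\label{DN}
Let $\gamma$ be bounded above and below and equal to $1$ outside $K$. Let $v_g$ be the harmonic
extension of $g$. Then
$$
\langle(\Lambda_\gamma-\Lambda_1)g_1,g_2\rangle=\int(\gamma-1)\nabla v_{g_1}\cdot\nabla u_{g_2},
$$
and $\|\nabla v_g\|_{L^2(K')}+\|\nabla u_g\|_{L^2(K')}\leq C\|g\|_{H^{-t}(\partial D)}$ for every
compact $K'\subset D$ and every $t\geq0$. If $\gamma_1,\gamma_2$ are two such conductivities of
class $C^2$, with potentials $q_1,q_2$, and if $u_j\in H^1(D)$ solves $\Delta u_j=q_ju_j$, then
$$
\int(q_1-q_2)u_1u_2=\langle(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})u_1|_{\partial D},u_2|_{\partial D}\rangle .
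$$
\end{lem}

The identities are Green's formula. The bound on $v_g$ holds because the Poisson kernel is smooth
on $K'\times\partial D$. The bound on $u_g$ then follows from the energy estimate
$\|\nabla(u_g-v_g)\|_{L^2(D)}\leq C\|\nabla v_g\|_{L^2(K)}$.

For the next lemma, see \cite[Section 2.8]{BCD11}. The statement on $\Omega\times\R^d$ follows by
extension.

\begin{lem}\label{besov}
Let $X$ be a Besov space of positive smoothness on $\R^d$, or $H^s(\Omega\times\R^d)$ with $s>0$
and $\Omega$ a ball. Then $\|FG\|_X\leq C(\|F\|_\infty\|G\|_X+\|G\|_\infty\|F\|_X)$. Composition
with a smooth function vanishing at $0$ maps bounded sets of real functions in $X\cap L^\infty$ to
bounded sets of $X$.
\end{lem}

The following estimate is due to Stampacchia \cite{Sta65} for $p=1$. It is the energy estimate for
$p=2$, and the other cases follow by interpolation.

\begin{lem}\label{elliptic}
Let $a$ be bounded above and below by positive constants, and $F\in L^2(D)$. If $z\in H^1_0(D)$
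solves $\operatorname{div}(a\nabla z)=F$, then $\|z\|_{W^{1,p}(D)}\leq C\|F\|_{L^p(D)}$ for
$1\leq p\leq2$.
\end{lem}

\begin{lem}\label{conv}
If $\sigma>d/2$ and $0\leq t\leq\sigma$, then
$\int\jp\xi^{-2t}\jp{\xi-\xi'}^{-2\sigma}d\xi\leq C\jp{\xi'}^{-2t}$.
\end{lem}

Indeed, the integrand is at most $C\jp{\xi'}^{-2t}\jp{\xi-\xi'}^{-2\sigma}$ when
$|\xi|\geq|\xi'|/2$, and at most $C\jp{\xi'}^{-2t}\jp\xi^{-2\sigma}$ otherwise.

\section{Auxiliary proofs}\label{app:aux}

\paragraph{Proof of Lemma \ref{kernel}.}
We use Bernstein polynomials, as in the classical design of maximally flat filters. Let
$g=g_0\star g_0$, where $g_0$ is a smooth radial probability density supported in $B_{1/2}$. Then
$0\leq\hat g\leq1$ and $1-\hat g(\xi)=O(|\xi|^2)$. Let $\Phi$ be smooth on $[0,1]$, with $\Phi(0)=0$
and $\Phi=1$ on $[1/2,1]$. Define
$$
\Phi_N(t)=\sum_{j=0}^N\Phi(j/N)\binom Njt^j(1-t)^{N-j},\qquad\hat h_N=\Phi_N\circ\hat g .
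$$
Since $\Phi_N(0)=0$, $h_N$ is a linear combination of the convolution powers $g^{\star j}$,
$1\leq j\leq N$. It is thus smooth, radial and supported in $B_N$. The polynomial $1-\Phi_N$
involves only the indices $j<N/2$, so $1-\hat h_N(\xi)=O(|\xi|^{N+1})$.

Bernstein polynomials satisfy $\|\Phi_N^{(i)}\|_\infty\leq\|\Phi^{(i)}\|_\infty$ on $[0,1]$. Hence
$|\hat h_N|\leq C\hat g$, and by the chain rule $(\hat h_N)$ is bounded in the Schwartz space. It
converges pointwise to $\Phi\circ\hat g$, and therefore also in that space. \qed

\paragraph{Proof of Lemma \ref{complete} for $d\geq3$.}
Choose $\theta\in[0,1)$ with $t\leq s+\theta$. Fix $\xi$, and orthonormal vectors $n,n'$ orthogonal
to $\xi$. For large $\tau$, Lemma \ref{cgo} applies to
$$
\zeta_{1,2}=\pm\tau n+i\Big(-\xi/2\pm\sqrt{\tau^2-|\xi|^2/4}\ n'\Big).
$$
By (\ref{identity}), $|\hat f(\xi)|\leq C\tau^{\theta-1}\|e^{-i\xi\cdot x}f\|_{H^{-s-\theta}}$.
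Letting $\tau\to\infty$ gives $\hat f(\xi)=0$. \qed

\paragraph{Proof of Lemma \ref{complete} for $d=2$.}
We first show that $f\in H^1$. Take $\theta$ as above and let $\tau\to\infty$ in (\ref{mid}). We
see that $f\in H^{-t'}$ implies $f\in H^{1-\theta-t'}$ for $0\leq t'\leq t$. After finitely many
steps $f\in L^2$. One more step, with $\theta=t'=0$, gives $f\in H^1$.

Identify $\R^2$ with $\mathbb C$. Let $\partial^{-1}$ and $\bar\partial^{-1}$ be the convolutions
with $1/(\pi\bar z)$ and $1/(\pi z)$. They map $L^{6/5}(B_1)$ into $L^2(B_1)$, and $L^2(B_1)$ into
$H^1(B_1)$. For $z_0\in B_{1/2}$ and $\lambda\geq1$, put
$E(z)=\exp\big(i\lambda(z-z_0)^2+i\lambda(\bar z-\bar z_0)^2\big)$, which has modulus one. We claim
that for $F\in H^1$ supported in $K$,
\begin{equation}\label{osc}
\|\partial^{-1}(EF)\|_{L^2(B_1)}+\|\bar\partial^{-1}(EF)\|_{L^2(B_1)}\leq C\lambda^{-2/3}\|F\|_{H^1}.
\end{equation}
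Let $\chi_\lambda(z)=\chi(\sqrt\lambda(z-z_0))$, with $\chi$ as in Lemma \ref{cgo}, and
$F_1=(1-\chi_\lambda)F/(2i\lambda(z-z_0))$. Then
$$
\partial^{-1}(EF)=EF_1+\partial^{-1}\big(E(\chi_\lambda F-\partial F_1)\big).
$$
We have $\|F\|_6\leq C\|F\|_{H^1}$ and $|\nabla\chi_\lambda|\leq C/|z-z_0|$. Moreover $1/|z-z_0|$
has $L^3$ norm $C\lambda^{1/6}$ on $\{|z-z_0|\geq\lambda^{-1/2}\}$. By H\"older's inequality,
$\|F_1\|_2$, $\|\chi_\lambda F\|_{6/5}$ and $\|\partial F_1\|_{6/5}$ are all at most
$C\lambda^{-2/3}\|F\|_{H^1}$. The operator $\bar\partial^{-1}$ is treated in the same way, and
(\ref{osc}) follows.

Multiplication by $q_1$ is bounded on $H^1$, because $s>1$. For large $\lambda$, (\ref{osc}) allows
us to solve
$$
v_1=\bar\partial^{-1}g_1,\qquad
g_1=\tfrac14\mathbf 1_{B_1}\bar E\,\partial^{-1}\big(Eq_1(1+v_1)\big)
$$
by a Neumann series, with $\|g_1\|_2+\|v_1\|_{H^1(B_1)}\leq C\lambda^{-2/3}$. Since
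$\Delta=4\partial\bar\partial$, the function $u_1=e^{i\lambda(z-z_0)^2}(1+v_1)$ solves
$\Delta u_1=q_1u_1$ in $D$. Exchanging $\partial$ and $\bar\partial$ gives a solution
$u_2=e^{i\lambda(\bar z-\bar z_0)^2}(1+v_2)$ for $q_2$. The assumption $\cN(f)=0$ yields
$\int Ef(1+v_1)(1+v_2)=0$. By (\ref{osc}),
$$
\int Efv_1=-\int\bar\partial^{-1}(Ef)\,g_1=O(\lambda^{-4/3}),
$$
and similarly for $v_2$. Also
$|\int Efv_1v_2|\leq\|f\|_2\|v_1\|_{L^4(B_1)}\|v_2\|_{L^4(B_1)}=O(\lambda^{-4/3})$. Thus
$\lambda\int Ef\to0$, uniformly in $z_0\in B_{1/2}$. But as a function of $z_0\in\R^2$,
$(2\lambda/\pi)\int Ef$ has Fourier transform $e^{-i(\xi_1^2-\xi_2^2)/(8\lambda)}\hat f(\xi)$, so it
converges to $f$ in $L^2$. Hence $f=0$. \qed

\end{document}
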